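# Hyperbolic equilibria with real spectrum are o-minimal: finite cyclicity in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one o-minimal structure that defines Ilyashenko's almost regular germs and the local flow of every analytic family of vector fields near a hyperbolic equilibrium with real spectrum. The dimension is arbitrary, and the eigenvalues may vary, collide and resonate. This proves a conjecture of Speissegger. It also extends Mourtada's bounds on the number and multiplicity of limit cycles from the plane to every dimension.

## 1. Introduction

### Known results

Mourtada [M, Théorème 0] considers any analytic unfolding of a planar monodromic hyperbolic polycycle. His theorem bounds the number and the multiplicities of the nearby limit cycles. He also asks whether his algebras of Dulac-type germs come from an o-minimal structure. The best related results I know are the following.

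* **The plane.** The preprint [O] gives a degree-dependent bound on the number of limit cycles of polynomial fields. From it, Gulkanov [G] derives uniform finiteness for generic smooth families on the sphere. These theorems allow degenerate singularities. They are two-dimensional and do not assert o-minimality.
* **O-minimality.** Kaiser, Rolin and Speissegger [KRS] treat nonresonant planar saddles, in families with fixed linear parts. Speissegger [Sp, §7] conjectured that Ilyashenko's whole class of almost regular germs generates an o-minimal structure. Hardy fields containing this class are constructed in [Sp, GKS].
* **Higher dimensions.** Kaloshin [Ka] obtains finite cyclicity for polycycles of finite codimension, under additional nondegeneracy conditions on the equilibria. Nicolaescu [N] obtains o-minimal gradient flows for metrics that make the field analytically linearizable at the critical points.

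### New results

For $z_0\in\mathbb R^p$ and $\varepsilon>0$ put
$$U_\varepsilon(z_0)=\{(T,z)\in\mathbb C\times\mathbb C^p:\ |z-z_0|<\varepsilon,\ \ |T|^{1/2}+|T|\,|\mathrm{Im}\,z|<\varepsilon\,\mathrm{Re}\,T\}.$$

**Definition.** A real analytic function $F(T,z)$ on $[1,\infty)\times[-1,1]^p$ is an *almost regular family* if, for each $z_0\in[-1,1]^p$, the following hold.

1. $F$ extends to a bounded holomorphic function on some $U_\varepsilon(z_0)$.
2. There is a finite-dimensional real vector space $V$ of real analytic germs at $z_0$ with this property. For arbitrarily large $N$ there are $\mu_1,\dots,\mu_r\in V$, not necessarily distinct, with $\mu_i(z_0)<N$, such that for each real $z$ near $z_0$
$$\prod_i(\partial_T+\mu_i(z))\,F(T,z)=O(e^{-NT})\qquad(T\to+\infty).$$

The neighbourhood in (2) may depend on $N$, and the implied constant may depend on $z$.

Restricted analytic functions and $e^{-T}$ are examples. So, after translating $T$, is every real germ that is bounded and holomorphic on a standard quadratic domain and has there an expansion $\sum P_k(T)e^{-\nu_kT}$, with polynomials $P_k$ and real $\nu_k\to\infty$. This covers Ilyashenko's class, in the coordinate $T=-\log x$.

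**Theorem A.** *The expansion of the real field by all almost regular families is o-minimal.*

Below, "definable" refers to this structure. A periodic orbit is *isolated* if it gives an isolated fixed point of its Poincaré map $\Pi$. Its *multiplicity* is $\dim\mathbb R[[x]]/(\Pi-\mathrm{id})$.

**Theorem B.** *Let $X_\nu$ be an analytic family of vector fields on an open set $W\subset\mathbb R^n$, with flow $\phi_\nu^t$. Let $K\subset W$ and the parameter set $P$ be compact and subanalytic. Assume that for $\nu\in P$ every zero of $X_\nu$ has only real nonzero eigenvalues. Fix $L>0$.*

*(a) The map $(\nu,t,a)\mapsto\phi_\nu^t(a)$ is definable on a definable set containing all $(\nu,t,a)\in P\times[0,\infty)\times K$ whose orbit segment lies in $K$ and has arc length at most $L$.*

*(b) There is $N$ such that, for every $\nu\in P$, at most $N$ periodic orbits in $K$ of length at most $L$ are isolated. Every periodic orbit in $K$ of length at most $L$ has multiplicity either at most $N$ or infinite.*

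Time and period are not bounded here. Orbits making at most $m$ turns along a polycycle have bounded length. So (b) gives finite $m$-cyclicity for hyperbolic polycycles with real spectrum, in every analytic family and every dimension.

Real spectrum cannot be dropped, because of Shilnikov's saddle-focus loop [Sh1]. The length bound cannot be dropped, because of horseshoes.

**Corollary C.**

1. *The Dulac map of a hyperbolic saddle in any analytic planar family is, as a germ, definable jointly in the point and the parameter.*
2. *Let $K\subset\mathbb R^2$ be compact and subanalytic, and let all zeros of $X_{\nu_0}$ in $K$ be hyperbolic saddles. For $\nu$ in a small ball about $\nu_0$, the number and multiplicities of the limit cycles in $K$ are bounded. The set of such $\nu$ with exactly $k$ limit cycles in $K$ is definable, so it has finitely many components.*
3. *The gradient flow $\mathbb R\times M\to M$ of any analytic Morse function on a compact analytic Riemannian manifold is definable.*

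The first assertion of (2) contains Mourtada's theorem. Our bounds are not effective. We do not treat nonhyperbolic equilibria or the whole of Mourtada's algebras.

### Tools and credit

No result of [M] or [O] is used. Quasianalyticity through Phragmén–Lindelöf is Ilyashenko's idea [I], and §3 adapts the iterated constructions of [Sp, GKS]. Ordering the scales of an escaping point also underlies [O]. The passage from finiteness to uniform finiteness follows Lion [L]; see also [O]. The boundary value problem in §6 is Shilnikov's [Sh2]. Besides textbook facts, we use the following theorem.

**Wilkie's theorem** [W, Theorem 1.9]. *Consider an expansion of the real ordered field by total $C^\infty$ functions. Suppose that for each quantifier-free definable set, parameters allowed, its intersections with affine subspaces have a bounded number of connected components. Then the expansion is o-minimal.*

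We work in a polysaturated nonstandard extension and omit stars on functions. At a nonstandard point, $o$ and $O$ mean that a ratio is infinitesimal or finite, and $x\approx y$ means that $x-y$ is infinitesimal. Paths and neighbourhoods are internal. The *monad* of a filter is the intersection of the extensions of its members. A standard property that holds throughout the monad holds on some member of the filter.

## 2. Three analytic lemmas

**Lemma 1 (Newton).** *Let $G=(G_1,\dots,G_c)$ be holomorphic on the ball of radius $1/R$ about $a\in\mathbb C^n$, with first and second derivatives bounded by $R\ge R_0(n)$. Let $D$ be its Jacobian matrix at $a$ in the first $c$ variables. Suppose*
$$|\det D|\ge 1/R,\qquad |G(a)|\le r^2,\qquad r\le R^{-n-3}.$$
*Then $\delta\mapsto\delta-D^{-1}G(a+(\delta,0))$ is a contraction of $\{|\delta|\le r\}$ with ratio at most $1/R$.*

*Proof.* We have $\|D^{-1}\|\le C_nR^n$. So the map has derivative at most $C_n'R^{n+1}r\le 1/R$, and it moves $0$ by at most $r/2$. ∎

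We call the resulting zero of $G$ the *correction* of $a$. It depends analytically on $a$ and is real for real data.

**Lemma 2.** *Let $g$ be holomorphic with $|g|\le C$ on $\{|T|^{1/2}<\varepsilon\,\mathrm{Re}\,T\}$, and let $g=O(e^{-NT})$ on the real axis. Then $|g|\le Ce^{-N\,\mathrm{Re}\,\varphi}$ on this domain, where $\varphi(T)=T-2\varepsilon^{-1}T^{1/2}$.*

*Proof.* On the boundary, $\mathrm{Re}\,\varphi\le0$. The function $ge^{N\varphi}$ has exponential type and is bounded on the real axis. Each half of the domain lies in a quadrant, so Phragmén–Lindelöf shows that it is bounded. It is therefore bounded by its boundary bound $C$. ∎

Fix $F,z_0,V$ as in the definition. Call $(T,z)$ *remote* if it lies in ${}^*U_\varepsilon(z_0)$ for every standard $\varepsilon>0$. An *exponential polynomial* is a real function $E(T,z)$, entire in $T$ and holomorphic near $z_0$, that is annihilated by some $\prod(\partial_T+\mu_i(z))$ with $\mu_i\in V$. Its partial derivatives are annihilated by powers of the same operator.

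**Lemma 3.** *At remote points, $\partial^\beta F=O(|T|^{|\beta|})$. For each $N$ there is an exponential polynomial $E$ with $\partial^\beta(F-E)=O(e^{-N\,\mathrm{Re}\,T})$ at all remote points, for all standard $\beta$.*

*Proof.* The polydisc of radius $1/|T|$ about a remote point consists of remote points. Cauchy's inequalities give the first claim and reduce the second to $\beta=0$.

Take $N$ and the operator $\mathcal P$ from the definition, and put $g=\mathcal PF$. This function is bounded on some $U_\varepsilon(z_0)$. At remote points with $z$ real, Lemma 2 gives
$$|g|\le e^{-(N-o(1))\mathrm{Re}\,T}.$$
For a remote point $(T,x+iy)$, apply the two-constants theorem to $s\mapsto g(T,x+sy)$ on an upper half-disc of standard radius $R$. The diameter has harmonic measure $1-O(1/R)$ at $s=i$. Since $R$ is arbitrary, the same estimate holds at all remote points.

Choose $N'<N$ larger than $N-1$ and all $\mu_i(z_0)$. Then $|g|\le e^{-N'\mathrm{Re}\,T}$ on some $U_{\varepsilon'}(z_0)$. This domain is stable under positive translation of $T$. For small $\varepsilon'$, the operator
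$$g\mapsto-\int_0^\infty e^{\mu_i(z)s}g(T+s,z)\,ds$$
is a right inverse of $\partial_T+\mu_i$ and preserves the estimate up to a constant. We obtain $g_1=O(e^{-N'\mathrm{Re}\,T})$ with $\mathcal Pg_1=g$. Then $E=F-g_1$ solves $\mathcal PE=0$, so it extends to an exponential polynomial. Finally, $N$ can be taken arbitrarily large. ∎

## 3. Hardy fields with complex continuation

For a field $k$, let $\Lambda(k)$ be the field of series $b=\sum a_\alpha m^\alpha$, with $a_\alpha\in k$ and real exponents, only finitely many of which lie below any given bound. It is complete for the valuation $\mathrm{ord}$, the least exponent. Write $b_N$ for the part of $b$ with $\alpha\le N$.

Put $\Pi_R=\{\mathrm{Re}\,\zeta>0,\ |\zeta|>R\}$. A *good pair* $(H,S_H)$ consists of a real closed Hardy field $H\supset\mathbb R$ of analytic germs at $+\infty$ and an element $S_H\to+\infty$ of $H$, such that:

* **(H1)** $\log|h|=O(S_H)$ for all $h\in H^\times$.
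* **(H2)** If $h,S\in H$ and $S/S_H\to+\infty$, then $h\circ S^{-1}$ extends holomorphically to some $\Pi_R$ and has a limit in $\mathbb C\cup\{\infty\}$ at infinity there.

The convergent Puiseux series in $1/t$, with $S_H=t$, form a good pair.

**Proposition 4.** *Let $(H,S_H)$ be good, and let $S\in H$ satisfy $S/S_H\to+\infty$. Use $\zeta=S$ as the variable and put $m^\alpha=e^{-\alpha\zeta}$. There is a filter $\mathcal D$ containing every $\Pi_R$, with a base of connected open sets containing all large reals, such that:*

1. *Along $\mathcal D$, $\mathrm{Re}\,\zeta\to+\infty$ and $\log|h|=o(\mathrm{Re}\,\zeta)$ for all $h\in H^\times$.*
2. *Let $a,T\in H$, with $a$ bounded, $T\to+\infty$ and $T=O(S)$. Along $\mathcal D$, $\mathrm{Re}\,T>0$ and $|T|^{1/2}+|T||\mathrm{Im}\,a|=o(\mathrm{Re}\,T)$.*
3. *Let $H'$ consist of the real germs $f$, holomorphic on a member of $\mathcal D$, for which some $\hat f\in\Lambda(H)$ satisfies $f-\hat f_N=o(|m|^N)$ along $\mathcal D$ for every $N$. Then $f\mapsto\hat f$ is an injective ring homomorphism, every $f\in H'$ has a limit along $\mathcal D$, and $(H',S)$ is good.*

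*Proof.* **The filter.** Call $e\in H$ a *gauge* if $e\to0$ and $\zeta^{1/4}e\to+\infty$. Put $\eta=-\zeta e'$. Then $\int^\infty\eta\,d\zeta/\zeta<\infty$, and $\zeta^{1/4}\eta\to+\infty$ by l'Hôpital's rule. Hence $\zeta\eta'/\eta$ has a limit $l\in[-1/4,0]$. By (H2), uniformly for $|\theta|<\pi/2$,
$$\eta(re^{i\theta})=\eta(r)(e^{il\theta}+o(1)),\qquad\text{and}\qquad \eta(r')\asymp\eta(r)\ \text{ when } r'\asymp r.\tag{3.1}$$

Let $\mathcal D$ be generated by the sets
$$D(e,R)=\{|\zeta|>R,\ |\arg\zeta|<\pi/2-\eta(|\zeta|)\}.$$
They form a filter base because germs in $H$ are comparable. Write $\chi(\zeta)=\cos\arg\zeta$. Since $\sqrt e$ is also a gauge, along $\mathcal D$ we have $\eta(|\zeta|)=o(\chi(\zeta))$, and hence $|\zeta|^{-1/4}=o(\chi(\zeta))$.

For bounded $a\in H$, choose a gauge with $a-\lim a=o(e)$. Then $\zeta a'=o(\eta)$ on the real axis, and so on $\Pi_R$. Integration along circles gives
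$$\mathrm{Im}\,a(\zeta)=o(\eta(|\zeta|))\quad\text{on }\Pi_R.\tag{3.2}$$

**Proof of (1).** By (H1), $h'/h\to0$. Apply (3.2) to $h'/h$ and integrate along a ray:
$$\log|h(re^{i\theta})|=O(1)+o(r\cos\theta)+O\Big(\int_R^r\eta\Big).$$
The last integral is $O(r\eta(r))$, which is $o(\mathrm{Re}\,\zeta)$ along $\mathcal D$.

**Proof of (2).** The germ $b=\zeta T'/T$ has a limit in $[0,1]$, and $\partial_\theta\arg T=\mathrm{Re}\,b$. If the limit is less than $1$, then $T$ stays in a proper subsector of the right half-plane, and the claim follows.

If the limit is $1$, then $|T|\ge|\zeta|^{1/2}$, so by (3.2) it suffices to show $\chi(T)\ge\chi(\zeta)/2$. When $T/\zeta$ has a positive limit, apply (3.2) to $T/\zeta$. Otherwise $\psi=1-b$ is positive, tends to $0$, and satisfies $\int^\infty\psi\,d\zeta/\zeta=\infty$. This forces $\zeta\psi'/\psi\to0$. Hence $0<\mathrm{Re}\,b<1$ on some $\Pi_R$, and $|\arg T|\le|\arg\zeta|$.

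**Injectivity in (3).** By (1), expansions are unique and respect sums and products. Suppose $\hat f=0$. Then $f$ is bounded on some $D(e,R)$.

Let $e_1=\sqrt e$ and $\eta_1=-\zeta e_1'$. By (3.1), the argument of $\zeta\exp e_1(\zeta)$ has $\theta$-derivative between $0$ and $1-\eta_1(|\zeta|)/2$. Since $\eta=o(\eta_1)$, this map sends some $\Pi_{R'}$ into $D(e,R)$. Its composite with $f$ is bounded and decays faster than every exponential on the real axis. Lemma 2, with $N\to\infty$, gives $f=0$.

**Field properties.** A nonzero $f\in H'$ therefore equals $am^\alpha(1+O(|m|^c))$, with $a\in H^\times$ and $c>0$. It follows that $H'$ is a field, that its elements have limits along $\mathcal D$, and that (H1) holds. The monad of $\mathcal D$ is stable under bounded translations, so Cauchy's inequality gives closure under differentiation.

Suppose a polynomial $p$ over $\{\mathrm{ord}\ge0\}$ satisfies $\mathrm{ord}\,p(0)>0=\mathrm{ord}\,p'(0)$. Lemma 1 applies on one member of $\mathcal D$, with $R=|m|^{-c}$ for small $c>0$. The iterates lie in $H'$, and the $j$th is within $|m|^{cj}$ of the limit. So the limit lies in $H'$. Thus $H'$ is henselian, with value group $\mathbb R$ and residue field $H$. It is therefore real closed.

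**Property (H2).** Let $Y\in H'$ with $Y/\zeta\to+\infty$, and write $\zeta Y'/Y=1+\psi$. Then $\psi>0$ and $\int^\infty\psi\,d\zeta/\zeta=\infty$. So $\eta=o(\psi)$ for every gauge.

Take any sufficiently small $D(e,R)$. In the coordinate $\sigma=\log\zeta$, it contains the disc about $\log r$ of radius $\rho=\pi/2-C\eta(r)$, for all large $r$. On this disc,
$$|1+\psi|\ge1+\tfrac12\min(\psi(r),1).$$
Indeed, if $\lim\psi>0$, use the limit of $\psi$ along $\mathcal D$. If $\psi\to0$, use $\zeta\psi'/\psi\to0$.

By Cauchy's existence theorem, the equation $d\sigma/d\log Y=1/(1+\psi)$ has a solution with values in this disc, defined on the disc about $\log Y(r)$ of radius
$$\rho\,\big(1+\tfrac12\min(\psi(r),1)\big)>\pi/2.$$
These solutions agree on the real axis and glue. So $Y^{-1}$ maps some $\Pi_{R'}$ into $D(e,R)$. This proves (H2). ∎

## 4. Connecting a nonstandard point to a standard curve

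### 4.1. Setting

Fix an infinitesimal point $v\in{}^*\mathbb R^n$. Fix finitely many triples $(F_j,\tau_j,z_j)$, where:

* $F_j$ is an almost regular family;
* $\tau_j\in\mathbb R\{w\}$ and $\tau_j(0)=0<\tau_j(v)$;
* $z_j$ is a tuple from $\mathbb R\{w\}$, with $z_j(0)$ in the parameter cube of $F_j$.

We call $T_j=1/\tau_j$ the *times*. Let $V_j$ be the space attached to $F_j$ at $z_j(0)$, enlarged to contain $1$.

The real span of the numbers $\mu(z_j(v))T_j(v)$, for $\mu\in V_j$, is finite-dimensional. It has a basis of positive elements in distinct archimedean classes. For each finite basis element, add its infinitesimal part as a coordinate of $v$. For each infinite one, add its reciprocal as a coordinate, and add the corresponding time, with $F=0$ and $V=\mathbb R$. Call these added times *clocks* $L_i$. Finally, add all infinitesimal ratios $\tau_i(v)/\tau_j(v)$ as coordinates. We then have:

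* **(S1)** For $\mu\in V_j$, a relation $\mu(z_j)T_j=\sum\alpha_iL_i+b$ holds at $v$, with $\alpha_i\in\mathbb R$ and $b\in\mathbb R\{w\}$. In particular, every time is comparable at $v$ to exactly one clock.
* **(S2)** If $\tau_i(v)=o(\tau_j(v))$, then $\tau_i=w_l\tau_j$ holds at $v$ for some $l$.

A *level* is a convex subring $\mathcal O\supset\mathbb R$ of ${}^*\mathbb R$. Let $\mathfrak m$ be its maximal ideal. The time $T_j$ is *active* if $e^{T_j(v)}\in\mathcal O$. An infinitesimal $u\in{}^*\mathbb C^n$ is *admissible* if every active time is defined at $u$ and satisfies
$$\mathrm{Re}\,T_j(u)>0,\qquad |T_j(u)|^{1/2}+|T_j(u)|\,|\mathrm{Im}\,u|=o(\mathrm{Re}\,T_j(u)).$$
Then $(T_j(u),z_j(u))$ is remote. For real infinitesimal $u$, the condition just says $\tau_j(u)>0$.

Let $A$ be the ring of functions on admissible points generated over $\mathbb R\{w\}$ by
$$T_j,\qquad e^{\alpha T_j}\ \ (\alpha\in\mathbb R),\qquad(\partial^\beta F_j)(T_j,z_j),$$
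for the active times. It is closed under differentiation. Put
$$\mathfrak p=\{f\in A:f(v)\in\mathfrak m\},\qquad \Theta=2+\sum_{\rm active}|e^{T_j}|,\qquad \tau=\sum_{\rm inactive}|\tau_j|.$$
Lemma 3 and the definitions give:

* **(A1)** Each $f\in A$ is bounded by a standard power of $\Theta$ at all admissible points.
* **(A2)** Suppose $u$ is admissible, $u'\approx0$, and $|u'-u|\,|T_j(u)|^2\approx0$ for all active times. Then $u'$ is admissible and $T_j(u')\approx T_j(u)$ for these times.

By (A1), $A(v)\subset\mathcal O$, so $\mathfrak p$ is a prime ideal.

**Proposition 5.** *Let $A$ be the ring with all times active. Let $g\in A$ with $g(v)\ne0$, and let $\varepsilon>0$ be small and standard. There is a standard connected analytic manifold*
$$Y\subset\{|w|<\varepsilon,\ \text{all }\tau_j>0,\ g\ne0\},\qquad v\in{}^*Y,$$
*such that every $f\in A$ with $f(v)=0$ vanishes on ${}^*Y$ near $v$.*

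The proof is an induction on levels.

### 4.2. The induction hypothesis

A *regular system* is a tuple $G\in\mathfrak p^c$ together with a $c\times c$ Jacobian minor $J\notin\mathfrak p$. We allow $c=0$, with $J=1$. Renumber the variables so that $J$ uses the first $c$ of them, and put $d=n-c$.

By (A1), (A2) and Lemma 1, $G$ has a unique zero $v_G$ in $v+(\mathfrak m^c\times0)$. Moreover $f(v_G)-f(v)\in\mathfrak m$ for all $f\in A$.

Let $M$ be the real manifold $\{G=0,\ J\ne0\}$. Its tangent bundle is spanned by the derivations of $A$ given by
$$\xi_if=\det\frac{\partial(G,f)}{\partial(w_1,\dots,w_c,w_i)},\qquad i>c.$$
Write $\xi^\beta$ for a finite word in them, possibly empty.

For $g\in A\setminus\mathfrak p$, put $\ell=\log(\Theta+1/|gJ|)$. Let $M_g$ be the set of real admissible points of ${}^*M$ where $g\neq0$ and $\tau\ell\approx0$. It contains $v_G$.

Call the level *tame* if every regular system satisfies the following two conditions.

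* **(Q)** If $f\in A$ and all $\xi^\beta f$ lie in $\mathfrak p$, then $f$ vanishes on ${}^*M$ near $v_G$.
* **(C)** For each $g\in A\setminus\mathfrak p$ there are a good pair $(H,S_H)$ and a standard analytic map $\gamma:(t_0,\infty)\times(-1,1)^d\to M$, immersive in its second argument, with two properties:
  * For all infinite $t$ and all $s\in{}^*(-1,1)^d$, a path in $M_g$ joins $v_G$ to $\gamma(t,s)$.
  * For standard $s$, the curve $\gamma_s=\gamma(\cdot,s)$ satisfies $f\circ\gamma_s\in H$ for all $f\in A$, and $\tau(\gamma_s)S_H\to0$.

**Lemma 6.** *At a tame level, let $G$ be a regular system with $c$ maximal.*

*(a) Every $f\in\mathfrak p$ vanishes on ${}^*M$ near $v_G$, and hence along every path in $M_g$ starting at $v_G$.*

*(b) For countable $Z\subset A\setminus\mathfrak p$, one can choose a standard $s$ in (C) so that $f\circ\gamma_s\ne0$ in $H$ for all $f\in Z$.*

*Proof.* Maximality gives $\xi_i\mathfrak p\subset\mathfrak p$. So (a) follows from (Q) and the identity theorem.

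If $f\notin\mathfrak p$, then $f(v_G)\ne0$. By the identity theorem along the path, $f(\gamma(t,\cdot))\not\equiv0$ for infinite $t$, and hence for all large standard $t$. So the analytic germ $f\circ\gamma_s$ is zero only for a null set of $s$. This gives (b). ∎

**The first level is tame.** If $\mathcal O$ is the ring of finite numbers, then $A=\mathbb R\{w\}$ and $M$ is a manifold through $0$. Property (Q) is Taylor's theorem. For (C), give the last $d$ coordinates the values $s/t^2$ and use the Puiseux pair.

**A union of tame levels is tame.** Levels are totally ordered by inclusion. Fix $G,J,g$ for the union. A sufficiently large member has the same active times, and $J(v),g(v)$ are units in it. It has the same $A$, $v_G$ and $M_g$, and its ideal $\mathfrak p$ contains that of the union. So (Q) and (C) are inherited.

### 4.3. The inductive step

Let $\bar{\mathcal O}$ be tame, and mark its objects with bars. Let $\bar v$ be the zero attached to a maximal regular system. Suppose that $\bar v\ne v$ or that some time is inactive. We construct a larger tame level.

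**Step 1: the next level.** Let $S$ be the minimum of $\log(1/|v-\bar v|)$ and the inactive $T_j(v)$. Then $e^S\notin\bar{\mathcal O}$. Put
$$\mathcal O=\{x:\ |x|\le e^{NS}\text{ for some standard }N\}.$$
The *new* active times are those comparable to $S$ at $v$. By (A2), $\bar v$ is admissible at this level.

If there are new times, let $L$ be the clock among them, and replace $S$ by the comparable number $L(\bar v)$. Fix a standard $\kappa>0$ with $|v-\bar v|\le e^{-2\kappa S}$.

Let $k$ be the fraction field of $\bar A/\bar{\mathfrak p}$. By Lemma 6, evaluation at $\bar v$ embeds $k$ in $\bar{\mathcal O}$. Thus every nonzero element of $k$ has size $e^{o(S)}$ at $\bar v$.

A *base point* is a pair $(u,\zeta)$, with $u$ admissible for $\mathcal O$ and $\mathrm{Re}\,\zeta$ positive infinite, such that:

* $\bar{\mathfrak p}$ vanishes at $u$;
* $\log\bar\Theta(u)=o(\mathrm{Re}\,\zeta)$;
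* $\zeta=L(u)$, if there are new times.

For $\bar g\in\bar A\setminus\bar{\mathfrak p}$, call the base point *$\bar g$-good* if $\log|\bar g(u)|=o(\mathrm{Re}\,\zeta)$. By (A1), goodness for a product implies goodness for its factors. The pair $(\bar v,S)$ is a base point and is good for every such $\bar g$. At a base point we put $m^\alpha=e^{-\alpha\zeta}$.

**Step 2: expansions.** Let $B$ be the Tate algebra $\Lambda(k)\langle y_1,\dots,y_n\rangle$. Its elements are series as in §3 with coefficients in $k[y]$. A truncation can be evaluated at any base point that is good for its denominators.

**Lemma 7.** *There are a countable multiplicative set $Z\subset\bar A\setminus\bar{\mathfrak p}$ and a ring homomorphism $A\to B$, $f\mapsto\hat f$, with the following properties. All coefficients have denominators in $Z$, and $\widehat{\partial_if}=m^{-\kappa}\partial_{y_i}\hat f$. For each $f$ and $N$ there is $\bar g\in Z$ such that*
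$$f(u+m^\kappa y)=\hat f_N(y)+o(|m|^N)\tag{4.1}$$
*at every $\bar g$-good base point, for every finite complex $y$.*

*Proof.* We first expand the value $f(u)$ as a series $f^\circ\in\Lambda(k)$. It suffices to treat generators. Elements of $\bar A$ and the new times already define elements of $k$. Put the new $\tau_j$ in $Z$.

For a new time, multiplying the relation (S1) by $1/(T_jL)$ gives an element of $\bar{\mathfrak p}$. So the relation holds at every base point. It yields
$$e^{-\mu(z_j)T_j}=a(u)m^\alpha,\qquad \mathrm{Re}\,T_j=(\alpha_j+o(1))\,\mathrm{Re}\,\zeta,\tag{4.2}$$
where $a\in\bar A$, $\alpha\in\mathbb R$ and $\alpha_j>0$ do not depend on the base point.

By Lemma 3, we may replace $\partial^\beta F_j$, up to any prescribed power of $|m|$, by an exponential polynomial with exponents $\mu_i$. The differences $\mu_i(z_j)-\mu_l(z_j)$ that lie in $\bar{\mathfrak p}$ vanish at every base point. Put the other differences in $Z$. Over all integer orders of approximation, there are countably many.

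At good base points the exponents then have a fixed pattern of coincidences. Inverting a confluent Vandermonde matrix writes the exponential polynomial as $\sum p_i(T_j)e^{-\mu_i(z_j)T_j}$. The coefficients of the $p_i$ are fixed analytic germs divided by elements of $Z$. Now (4.2) gives the expansion.

A finite sum $\sum_{\alpha\le N}a_\alpha m^\alpha$ that is $o(m^N)$ at $(\bar v,S)$ must be zero. Hence the truncations are compatible, and $f\mapsto f^\circ$ is a well-defined homomorphism.

By (A1), (A2) and (4.2), $f$ is holomorphic and bounded by $|m|^{-C}$ on $|w-u|\le|m|^{\kappa/2}$. Here $C$ is standard and independent of the base point. Cauchy's inequalities show that
$$\hat f=\sum_\beta(\partial^\beta f)^\circ\,m^{\kappa|\beta|}y^\beta/\beta!$$
converges in $B$, since the term of index $\beta$ has order at least $\kappa|\beta|/2-C$. They also bound the Taylor remainders, which gives (4.1). The algebraic assertions follow from this formula and the Leibniz rule. ∎

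Now fix a regular system $(G,J)$ at the level $\mathcal O$. Write $v_G=\bar v+m^\kappa y^0$ at the base point $(\bar v,S)$. Then $y^0\approx0$. Evaluating at this base point, define
$$\hat{\mathfrak p}=\{b\in B:\ b_N(y^0)=o(m^N)\text{ for all standard }N\}.$$
If $b\notin\hat{\mathfrak p}$, there is a standard $K$ with $|b_N(y^0)|>m^K$ for all large $N$. Hence $\hat{\mathfrak p}$ is a prime ideal. By (4.1), $f\in\mathfrak p$ if and only if $\hat f\in\hat{\mathfrak p}$.

**Step 3: the paths in (C).** Let $g\in A\setminus\mathfrak p$. For use in Step 5, also fix any $h\in B\setminus\hat{\mathfrak p}$ with $\mathrm{ord}\,h\ge0$. We allow any countable enlargement of $Z$, and include the denominators of $h$.

Choose a standard $K>\kappa$ with two properties. First, $G,J,g$ and their derivatives up to order two are bounded by $|m|^{-K}$ on $|w-u|\le|m|^{\kappa/2}$, at every base point. Second, for all large $N$, the point $y^0$ satisfies
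$$|y|<1,\qquad|\hat G_N(y)|<m^N,\qquad|\hat J_N(y)|,\ |\hat g_N(y)|,\ |h_N(y)|>m^K.\tag{4.3}$$
Fix such a standard $N>3(n+3)(K+1)$.

Let $q$ list $m^N$, $m^K$ and the coefficients of the polynomials in $y$ appearing in (4.3). Its entries are finite sums in $\Lambda(k)$. Condition (4.3) is a standard semialgebraic condition on $(q,y)$.

By cylindrical decomposition, our point $(q,y^0)$ lies in the extension of a standard cell $X$ on which this condition holds. The projection $X\to X'$ to $q$-space has path-connected fibres and a continuous semialgebraic section $\sigma$.

Membership in $X'$ depends only on the signs of finitely many polynomials $p(q)$. Each $p(q)$ is a finite sum in $\Lambda(k)$. Let $\bar g$ be the product of:

* the new $\tau_j$;
* numerators and denominators of all nonzero coefficients of $q$ and of the $p(q)$;
* the elements supplied by Lemma 7 for $G,J,g$ at order $N$.

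At a real $\bar g$-good base point, each nonzero $p(q)$ has the sign of its leading coefficient.

Apply (C) and Lemma 6 at the lower level, with $\bar g$ and $Z$. We get a good pair $(H,S_H)$ and a curve $\bar\gamma$ on which $\bar{\mathfrak p}$ vanishes and no element of $Z$ has zero germ. For infinite $t$, a path $u$ in $\bar M_{\bar g}$ joins $\bar v$ to $\bar\gamma(t)$. The new $\tau_j$ do not vanish on it, so they stay positive.

We lift $u$ to a path of real $\bar g$-good base points satisfying $\tau(u)\zeta\approx0$. It will run from $(\bar v,S)$ to $(\bar\gamma(t),S_1(t))$, where $S_1\in H$ and $S_1/S_H\to+\infty$.

* *There are new times.* Take $\zeta=L(u)$ and $S_1=L\circ\bar\gamma$. Since $1/L\le\bar\tau$, we have $\bar\ell=o(\zeta)$ and $S_H=o(S_1)$. The relations (S2) belong to $\bar{\mathfrak p}$, and they give $\tau\zeta\approx0$.
* *There are no new times.* Then $\tau=\bar\tau$. Take
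$$S_1=\Big(\frac{S_H}{\bar\tau(\bar\gamma)+S_H^{-2}}\Big)^{1/2},\qquad \zeta=\frac{\bar\ell}{(\bar\tau\bar\ell+\delta)^{1/2}},$$
with $\delta$ a positive infinitesimal. The requirements $\bar\ell=o(\zeta)$ and $\bar\tau\zeta\approx0$ hold, and they are convex in $\zeta>0$. The prescribed end values of $\zeta$ also satisfy them. So we reach these values by moving $\zeta$ with $u$ fixed.

Along the lifted path the leading coefficients do not vanish. Hence the signs of the $p(q)$ are constant, and $q$ stays in ${}^*X'$.

First move $y^0$ to $\sigma(q)$ inside its fibre. Then follow the lifted path with $y=\sigma(q)$. This gives a path $a=u+m^\kappa y$ starting at $v_G$. Extend it by a straight segment to
$$a(t,s)=\bar\gamma(t)+m^\kappa\sigma(q(t))+m^{2N}(0,s),\qquad m=e^{-S_1(t)}.$$
By (4.1) and (4.3), along the whole path,
$$|G(a)|\le3m^N,\qquad |J(a)|,\ |g(a)|\ge m^K/2.\tag{4.4}$$

Apply Lemma 1 with $R=m^{-K-1}$ and $r=m^{N/3}$. The corrections form a path in ${}^*M$ starting at $v_G$. On it $|J|,|g|\ge m^{K+1}$, so $\ell=O(\zeta)$. Also $\tau\le\tau(u)+O(m^\kappa)$. Thus the path lies in $M_g$.

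Define $\gamma(t,s)$ to be the correction of $a(t,s)$. This is a standard map, defined for all large $t$. Its last $d$ coordinates show that it is immersive in $s$. Also $\tau(\gamma_s)S_1\to0$.

**Step 4: the Hardy field in (C).** Apply Proposition 4 to $S_1$, obtaining $\mathcal D$ and $H'$. Since $H'$ is real closed and contains the entries of $q(t)$, the bounded tuple $y^1=\sigma(q(t))$ lies in $H'^n$. In particular, $\gamma$ is analytic for large $t$.

Regard $\bar\gamma$ as a function of $\zeta=S_1$, and let $\zeta$ lie in the monad of $\mathcal D$. Every active time is $O(S_1)$ on the real curve, so $\bar\gamma(\zeta)$ is admissible by Proposition 4(2). The vanishing of $\bar{\mathfrak p}$, and the identity $L=\zeta$ when relevant, persist by analytic continuation. By Proposition 4(1), $(\bar\gamma(\zeta),\zeta)$ is a base point and is good for every element of $Z$.

Let $\iota$ denote restriction of coefficients to $\bar\gamma$. It is a ring homomorphism on series with denominators in $Z$. Formula (4.1) now gives, for every $f\in A$ and every bounded $y\in H'^n$,
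$$f(\bar\gamma+m^\kappa y)\in H',\qquad\text{with expansion }(\iota\hat f)(\hat y).\tag{4.5}$$

Fix a standard $s$. By (4.5), all Newton iterates starting from $a(\cdot,s)$ lie in $H'^n$. Elements of $H'$ have the same limits along $\mathcal D$ as on the real axis. So (4.4) implies the hypotheses of Lemma 1 on one member of $\mathcal D$, with $R=|m|^{-K-1}$ and $r=|m|^{N/3}$.

There the $j$th iterate is within $|m|^j$ of the limit. Hence $\gamma_s\in H'^n$, and (4.5) gives $f\circ\gamma_s\in H'$ for all $f\in A$. This proves (C), with the good pair $(H',S_1)$.

**Step 5: proof of (Q).** Suppose all $\xi^\beta f$ lie in $\mathfrak p$. We use the following standard facts [BGR, §§5.2.6, 6.1.2, 7.1.1]. The Tate algebra $B$ is Noetherian and Jacobson. A maximal ideal corresponds to a point $a$ over its residue field $\Lambda'$, which is finite over $\Lambda(k)$. In characteristic zero, Taylor expansion identifies the completed local ring with $\Lambda'[[y-a]]$.

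Since $B$ is Jacobson, some maximal ideal $\mathfrak n\supset\hat{\mathfrak p}$ omits $\hat J$. At the corresponding point, $\hat G=0$ is a formal manifold, and all tangential derivatives of $\hat f$ vanish. So every $\widehat{\xi^\beta f}$ lies in the ideal $(\hat G)$ of the completed local ring. By faithful flatness, it lies in $(\hat G)B_{\mathfrak n}$.

The ideal generated by these series is finitely generated. Hence a single $h\notin\mathfrak n$ satisfies
$$h\,\widehat{\xi^\beta f}=\sum_ib_{\beta i}\hat G_i\quad\text{for all }\beta,\qquad b_{\beta i}\in B.\tag{4.6}$$
Normalize $\mathrm{ord}\,h\ge0$. Add the countably many denominators in (4.6) to $Z$, and carry out Steps 3 and 4 with this $h$ and $g=1$.

Write $\gamma_0=\bar\gamma+m^\kappa y^2$. Then $\mathrm{ord}(\hat y^2-\hat y^1)\ge N/3-\kappa>K$. By (4.3), $(\iota h_N)(\hat y^1)$ has order at most $K$. Therefore $(\iota h)(\hat y^2)\ne0$.

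On the other hand, $(\iota\hat G)(\hat y^2)=0$ by (4.5). So (4.6) shows that each $(\xi^\beta f)\circ\gamma_0$ has zero expansion. By Proposition 4(3), it is the zero germ.

These functions are analytic on a common half-line, so they all vanish on it. Thus $f$ vanishes on $M$ near $\gamma_0(t)$ for all large $t$. By transfer and continuation along the path of Step 3, $f$ vanishes on ${}^*M$ near $v_G$. This proves (Q), so $\mathcal O$ is tame.

### 4.4. Proof of Proposition 5

The union of all tame levels is the largest tame level. By §4.3, all times are active there, and $v_G=v$ for a maximal regular system $G$.

Shrink $\varepsilon$ so that $G$ is analytic on $\{|w|<\varepsilon,\ \tau_j>0\}$. Let $Y$ be the component of $M\cap\{|w|<\varepsilon,\ \tau_j>0,\ g\ne0\}$ containing the tail of the curve $\gamma_0$ from (C). The path in (C) shows that $v\in{}^*Y$. Lemma 6(a) gives the vanishing statement. ∎

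## 5. Proof of Theorem A

Replace each almost regular family by the total analytic function
$$\tilde F(x_0,\dots,x_p)=F\Big(1+x_0^2,\frac{2x_1}{1+x_1^2},\dots,\frac{2x_p}{1+x_p^2}\Big).$$
The two are interdefinable. Let $\mathcal F_n$ be the algebra of functions on $\mathbb R^n$ generated by the coordinates and all derivatives of the functions $\tilde F(x_{i_0},\dots,x_{i_p})$.

**Lemma 8.** *Let $f_1,\dots,f_r\in\mathcal F_n$ and $x\in{}^*\mathbb R^n$. There is a standard connected set $Y$ with $x\in{}^*Y$ such that every real polynomial in the $f_i$ and their derivatives that vanishes at $x$ vanishes on $Y$.*

*Proof.* Put $w_i=x_i-\mathrm{st}(x_i)$ if $x_i$ is finite, and $w_i=1/x_i$ otherwise. Let $g$ be the product of the coordinates of the second kind.

Each $\tilde F$ involved becomes either an element of $\mathbb R\{w\}$ or a function $F_j(T_j,z_j)$ as in §4.1. Every polynomial in question is analytic on $\{g\ne0\}$, and lies in $A$ after multiplication by a power of $g$. Apply Proposition 5 and the identity theorem, and map the resulting manifold back to $x$-space. ∎

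**Finiteness.** Let $f\in\mathcal F_n$. By Lemma 8, the extensions of the standard connected subsets of $\{f=0\}$ cover ${}^*\{f=0\}$. By saturation, finitely many of them suffice. So $\{f=0\}$ has finitely many components.

**Uniformity for nondegenerate zeros.** We claim that for $G\in(\mathcal F_{n+q})^n$, the number of nondegenerate zeros of $G(\cdot,a)$ is bounded over $a\in\mathbb R^q$. We use induction on $q$, for all $n$ at once. The case $q=0$ follows from finiteness.

Suppose $G(\cdot,a^{(k)})$ has at least $k$ nondegenerate zeros, for each $k$. Write $a=(a',a_q)$ and consider the closed smooth curves
$$C_{a'}=\{(x,s,a_q):\ G=0,\ s\det\partial_xG=1\}.$$
The function $a_q$ has no critical point on $C_{a'}$, so it is injective on each component. Thus the curve associated with $a^{(k)}$ has at least $k$ components.

By Sard's theorem, the squared distance to some fixed point is a Morse function on all these countably many curves. It has a minimum on each component. These minima give nondegenerate zeros of one Lagrange multiplier system, whose only parameters are $a'\in\mathbb R^{q-1}$. This contradicts the induction hypothesis.

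**Uniformity for components.** Suppose $\{f(\cdot,a)=0\}$ has at least $k$ components. For suitable large $R$ and small $\delta>0$, the compact set $\{f^2+\delta|x|^2\le\delta R^2\}$ has at least $k$ components, and $\delta R^2$ is a regular value. A generic squared distance then has at least $k$ nondegenerate critical points on its boundary.

Apply the preceding claim to the Lagrange system, with $a,\delta,R$ and the centre as parameters. This bounds $k$ independently of $a$.

By introducing variables for subterms and inequalities, every quantifier-free definable set becomes a finite union of projections of such zero sets. Intersecting with an affine subspace only adds parameters. Wilkie's theorem now gives Theorem A. ∎

**Lemma 9 (multiplicities).** *Let $G(x,a)=0$ be a square system in $x$, built by composition from polynomials and almost regular families. Consider the zeros at which all the families are evaluated at interior points of their domains. Their finite multiplicities are bounded independently of $a$.*

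*Proof.* Introduce variables for subterms and for the substitutions defining $\tilde F$. At the zeros considered, the added equations can be solved nondegenerately for the added variables. This preserves local algebras, so we may assume $G\in(\mathcal F_{n+q})^n$.

By Nakayama's lemma, the multiplicity is at least $k$ exactly when
$$\dim\mathbb R[[y]]/\big((G(x+y,a))+(y)^k\big)\ge k.$$
This is a rank condition, expressed by the vanishing of polynomials in $G$ and its derivatives.

If the lemma fails, some nonstandard $(x,a)$ has multiplicity in ${}^*\mathbb N\setminus\mathbb N$. All these polynomials, for all standard $k$, vanish there. So they vanish on the set $Y$ of Lemma 8, and the multiplicity is $\infty$ at every point of $Y$. By transfer it is $\infty$ at $(x,a)$, a contradiction. ∎

## 6. Passage near an equilibrium

Consider a real analytic system in $u=(x,y)\in\mathbb R^n$, with parameter $z$ near $z_0$:
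$$\dot x=A(z)x+f(u,z),\qquad\dot y=B(z)y+g(u,z),\qquad f,g=O(|u|^2).$$
Assume that $-A$ and $B$ are upper triangular, with diagonal entries $\lambda_1(z),\dots,\lambda_n(z)$ that are positive at $z_0$.

**Proposition 10.** *For large $T$, small $c=(x_0,y_1)$ and $z$ near $z_0$, there is a unique small solution on $[0,T]$ with $x(0)=x_0$ and $y(T)=y_1$. Smallness is independent of $T$, and the length of the solution is uniformly bounded. After translating $T$ and rescaling the other variables, the components of $u(0)$ and $u(T)$ are almost regular families in $(T;c,z)$.*

*Proof.* The problem is equivalent to
$$x(t)=e^{tA}x_0+\int_0^te^{(t-r)A}f(u(r))\,dr,\qquad y(t)=e^{(t-T)B}y_1-\int_t^Te^{(t-r)B}g(u(r))\,dr.\tag{6.1}$$

**Complex continuation.** Let $(T,z)\in U_\varepsilon(z_0)$, with $T=a+ib$. We solve (6.1) on the polygonal path
$$0\to a/2\to a/2+ib\to T.$$
Fix $\theta>0$ with $3\theta<\min\lambda_i(z_0)$. Triangularity gives
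$$\|e^{sA}\|\le C(1+|s|)^n\max_i|e^{-\lambda_is}|.$$
We also have $|T|\le a^2$, $a>\varepsilon^{-2}$ and $|b\,\mathrm{Im}\,\lambda_i|\le C\varepsilon a$. So, for small $\varepsilon$ and $r$ preceding $t$ on the path,
$$\|e^{(t-r)A}\|\le e^{-2\theta\,\mathrm{Re}(t-r)}\cdot\begin{cases}C&\text{if }t-r\text{ is real},\\ |T|^{-1}e^{\theta a/2}&\text{otherwise.}\end{cases}$$

Put $\omega(t)=\exp(-\theta\min(\mathrm{Re}\,t,\ a-\mathrm{Re}\,t))$. In the second case $\mathrm{Re}\,r\le a/2\le\mathrm{Re}\,t$. Hence $\|e^{(t-r)A}\|\,\omega(r)^2$ is at most $Ce^{-\theta|t-r|}\omega(t)$ in the first case, and at most $\omega(t)/|T|$ in the second. It follows that
$$\|e^{tA}\|+\int_0^t\|e^{(t-r)A}\|\,\omega(r)^2\,|dr|\le C\omega(t).$$
The estimate for $B$ is symmetric.

Thus (6.1) is a contraction on a small ball for the norm $\sup|u|/\omega$. This is uniform in $(T,z)$ and in complex $c$ with $|c|\le2\rho$, for some $\rho>0$. For real data, $|\dot u|\le C\omega$ bounds the length, and the same argument with weight $1$ gives uniqueness among small solutions.

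Expand $u=\sum_ku_k(t,s,z)c^k$, where $s=T-t$. The coefficients are obtained recursively from (6.1), so they are entire in $(t,s)$ and holomorphic in $z$. Cauchy's inequality gives
$$|u_k(T,0,z)|\le C(2\rho)^{-|k|}\quad\text{on }U_\varepsilon(z_0).\tag{6.2}$$
So $u(T)$ satisfies condition (1) of the definition for $|c|\le\rho$.

**A degree bound.** Fix a real $z$. Put $\Sigma(z)=\sum\mathbb N\lambda_i(z)$ and $E=2n/\theta$. Say that $p(t,s)e^{-\alpha t-\beta s}$, with $p$ a polynomial and $\alpha,\beta\in\Sigma(z)$, has *class $j$* if
$$\deg_tp\le2E\alpha,\qquad\deg_sp\le2E\beta,\qquad\deg p\le E(\alpha+\beta)-jn.$$
We claim that each $u_k$ is a finite sum of terms of class 1.

This holds for $|k|=1$, since $E\lambda_i\ge2n$. A product of at least two terms of class 1 has class 2. By symmetry, it remains to show that the first integral in (6.1) sends class 2 to sums of terms of class 1.

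That integral is a combination of expressions
$$e^{-\alpha t-\beta s}\int_0^tr^l\,p(t-r,s+r)\,e^{(\alpha-\beta-\lambda)r}\,dr,\qquad l<n,\quad\lambda\in\{\lambda_i\}.$$

If $\alpha=\beta+\lambda$, the total degree grows by at most $n$, and the degree in $s$ does not grow. The degree in $t$ is at most $E(\alpha+\beta)\le2E\alpha$. So the result has class 1.

Otherwise, integrate by parts. The endpoint $r=0$ contributes a term with the same exponents and no larger degrees. The endpoint $r=t$ contributes a term with exponents $(\beta+\lambda,\beta)$. Its degree in $s$ is at most $2E\beta$, and its total degree is at most
$$n+\deg_sp\le n+2E\beta\le E(2\beta+\lambda)-n.$$
Both contributions have class 1, which proves the claim.

**Condition (2).** By the claim, $u_k(T,0,z)$ is a finite sum $\sum p_\alpha(T)e^{-\alpha T}$, with $\deg p_\alpha\le2E\alpha$ independently of $k$.

Fix a real $z_1$ near $z_0$. Take arbitrarily large $N<N'$ with $[N,N']\cap\Sigma(z_1)=\emptyset$, and put
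$$\mathcal P=\prod_{j\in\mathbb N^n,\ j\cdot\lambda(z_1)<N}(\partial_T+j\cdot\lambda(z))^{\lfloor2EN\rfloor+1}.$$
For real $z$ near $z_1$, every $\mathcal Pu_k(T,0,z)$ is $O(e^{-N'T})$. By (6.2), Cauchy's inequality and Lemma 2, it is at most
$$C'(2\rho)^{-|k|}e^{-N'T+C'\sqrt T},$$
with $C'$ independent of $k$. Summing over $k$ gives $\mathcal Pu(T)=O(e^{-NT})$. This is condition (2), with $V$ spanned by the $\lambda_i$. The argument for $u(0)$ is symmetric. ∎

## 7. Proofs of Theorem B and Corollary C

**Local equations.** Let $(a_0,\nu_0)\in K\times P$. If $X_{\nu_0}(a_0)\ne0$, orbit segments in a small ball about $a_0$ have short duration. They satisfy the restricted analytic equations $b=\phi_\nu^T(a)$. Near a zero, the same equations describe segments of duration at most any fixed $T_0$, once the ball is small enough.

For long segments near a zero, make an affine change of coordinates, analytic in $\nu$, that centres the zero and separates its stable and unstable spaces. For $\nu\in P$ the spectrum is real, so some block-orthogonal matrix $Q$ makes both blocks upper triangular.

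Treat $z=(\nu,Q)$ as a free parameter. Conjugate the field by $Q$, and delete the entries of the linear part below the diagonal. This analytic family has the form of §6. It is the conjugated original field whenever nothing is deleted. The pairs $(\nu,Q)$ with $\nu\in P$ near $\nu_0$, $Q$ block-orthogonal and nothing deleted form a compact subanalytic set. Finitely many applications of Proposition 10 cover this set. In each, the segment from $a$ to $b$ satisfies $n$ equations, expressing $y(a)$ and $x(b)$ as almost regular families in $(T;x(a),y(b),z)$.

By compactness of $K\times P$, we obtain $\delta>0$ and finitely many definable systems $\Phi(T,a,b,z)=0$ of $n$ equations with these properties.

* Each $\Phi$ is a submersion in $(a,b)$. For the permitted $z$, its solutions satisfy $b=\phi_\nu^T(a)$.
* Every orbit segment in $K$ of length at most $\delta$ solves one of the systems, with all arguments interior to their domains.

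**Proof of B(a).** A segment of length at most $L$ splits into $k=\lceil L/\delta\rceil$ such pieces. Chains of $k$ solutions with matching endpoints form a definable set. Record the parameter, the total time and the initial point. The resulting set $\Delta$ is as required, and the final point of the chain defines the flow on it.

**Proof of B(b).** The sets
$$E_\nu=\{(t,a):(\nu,t,a)\in\Delta,\ \phi_\nu^t(a)=a\}$$
form a definable family. So their numbers of components are bounded.

Let $\Gamma\subset K$ be an isolated periodic orbit of length at most $L$ and least period $t_\Gamma$. Then $\{t_\Gamma\}\times\Gamma$ is compact, connected and open in $E_\nu$. It is therefore a component. This bounds the number of such orbits.

For multiplicities, close up a chain of $k$ pieces representing the orbit. Confine each of its $k$ vertices to a hyperplane transverse to the flow. This gives one of finitely many square systems, whose parameters are the $z$'s and the hyperplanes.

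Locally, the components of $\Phi$ and those of $b-\phi_\nu^T(a)$ generate the same ideal, since both are submersions defining the same manifold. Eliminating the times and intermediate vertices identifies the local algebra with $\mathbb R[[x]]/(\Pi-\mathrm{id})$. Lemma 9 completes the proof. ∎

**Proof of C(1).** Let $K$ be a small closed disc about the saddle. By Proposition 10, orbit segments in $K$ have bounded length. A segment stays in $K$ exactly when all its initial subsegments belong to $\Delta$ and end in $K$. This is a definable condition, and so is first arrival at a compact analytic transversal. Moving the transversals along the separatrices only composes the map with restricted analytic maps.

**Proof of C(2).** Enlarge $K$ slightly to a compact semialgebraic set $K'$ with no additional zeros, and shrink the parameter ball. Outside small discs about the saddles, finitely many flow boxes cover $K'$. A closed planar orbit meets each transversal at most once. So its length outside the discs is bounded.

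It therefore crosses the annuli between these discs and the discs of twice the radius a bounded number of times. Each stay in a larger disc has bounded length. Hence all periodic orbits in $K'$ have bounded length, and Theorem B applies.

Planar limit cycles have finite multiplicity, so both bounds follow. By B(a), lying on a limit cycle in $K$, and lying on the same such cycle, are definable conditions. So is having exactly $k$ of them.

**Proof of C(3).** Embed $M$ analytically in some $\mathbb R^n$, and let $\pi$ be the nearest-point retraction of a tubular neighbourhood. Extend the gradient field $X$ of the Morse function $f$ by $X(\pi x)-(x-\pi x)$. All zeros of the extension have real nonzero spectrum.

Since $f$ is Morse, $|\nabla f|\ge c\,\mathrm{dist}(f,\text{critical values})^{1/2}$ for some $c>0$. So the lengths $\int df/|\nabla f|$ of trajectories are uniformly bounded. Apply B(a) to the extension and to its negative, with $K=M$. ∎
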